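\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\HHn}{\mathbb H\mathrm H^n}
\newcommand{\OH}{\mathbb O\mathrm H^2}
\newcommand{\N}{\mathsf N}
\newcommand{\Z}{\mathsf Z}
\newcommand{\ngo}{\mathfrak n}
\newcommand{\vg}{\mathfrak v}
\newcommand{\zg}{\mathfrak z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\pca}{\mathcal P}
\newcommand{\aca}{\mathcal A}
\newcommand{\lca}{\mathcal L}
\newcommand{\DE}{\Delta_{\mathrm E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Id}{Id}
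\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{teointro}{Theorem}
\renewcommand{\theteointro}{\Alph{teointro}}
\newtheorem{corintro}[teointro]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Einstein Dehn fillings]{Einstein Dehn fillings of quaternionic and octonionic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a finite-volume quaternionic or octonionic hyperbolic manifold with nilmanifold cusps, we show that every sufficiently long Dehn filling carries an Einstein metric of negative scalar curvature. This yields, in each dimension $4n\geq 8$, infinitely many closed aspherical Einstein manifolds whose fundamental groups have property (T) and which admit no metric of non-positive sectional curvature.
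\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An Einstein metric is a Riemannian metric whose Ricci tensor is a constant multiple of the metric. This article concerns the existence of such metrics on closed manifolds when the constant is negative. Outside K\"ahler geometry \cite{Aub78,Yau78}, one of the few known sources is Dehn filling. Thurston showed that the cusps of a hyperbolic $3$-manifold can be closed up by hyperbolic metrics in infinitely many ways \cite{Thu}. Anderson and Bamler then found Einstein metrics on the Dehn fillings of real hyperbolic manifolds of any dimension \cite{And06,Bam12}.

We solve the corresponding existence problem for the qua\-ter\-nionic hyperbolic spaces $\HHn$, $n\geq 2$, and for the octonionic hyperbolic plane $\OH$. Let $M$ be a complete, non-compact, finite-volume quotient of one of these spaces. We say that $M$ has \emph{nilmanifold cusps} if the cross-sections of its cusps are of the form $\Gamma_j\backslash\N$, where $\N$ is the horospherical group and $\Gamma_j<\N$ is a lattice. The centre $\Z$ of $\N$ is $\RR^3$ or $\RR^7$, and $\Gamma_j\cap\Z$ is a lattice in it. A primitive element $\sigma_j\in\Gamma_j\cap\Z$ makes $\Gamma_j\backslash \N$ a principal circle bundle over a nilmanifold. The \emph{Dehn filling} $M_\sigma$, $\sigma=(\sigma_j)$, is the closed manifold obtained by cutting off the cusps and gluing in the associated disc bundles. We write $|\sigma_j|$ for the length of the circles in a fixed cross-section.

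\begin{teointro}[Dehn filling]\label{thm_main}
Let $(M,g_M)$ be a complete, non-compact, finite-volume quotient of $\HHn$, $n\geq2$, or of $\OH$, with nilmanifold cusps. If $\min_j|\sigma_j|$ is sufficiently large, then $M_\sigma$ carries an Einstein metric $g_\sigma$ with the same Einstein constant as $g_M$.

The metrics $g_\sigma$ have uniformly bounded curvature. As $\min_j|\sigma_j|\to\infty$ they converge to $g_M$ in $C^{2}$ on compact subsets of $M$, and $\vol(g_\sigma)\to\vol(g_M)$.
\end{teointro}

Every non-compact finite-volume quotient has a finite cover with nilmanifold cusps \cite{Hum98}. At each cusp, Theorem \ref{thm_main} excludes only finitely many of the infinitely many choices of $\sigma_j$. Together with \cite{Thu,And06,Bam12}, it covers all the rank one spaces for which there is a choice to be made. Indeed, in the complex hyperbolic case the centre is one-dimensional, and the only filling is the toroidal compactification. For a different way of closing complex hyperbolic cusps, by K\"ahler--Einstein metrics, see \cite{FHJ}.

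As far as we know, all earlier gluing constructions of closed Einstein manifolds from negatively curved locally symmetric spaces start from real or complex hyperbolic geometry. Besides those just mentioned there are the branched covers of \cite{FP20,HJ,GH}. These require totally geodesic submanifolds of codimension two, which $\HHn$ and $\OH$ do not have. The two spaces are in fact known for their rigidity: their lattices are superrigid \cite{Cor92}, and the Ricci flow undoes every sufficiently small uniform perturbation of the metric \cite{Bam15}.

Long fillings of real and complex hyperbolic manifolds carry metrics of non-positive curvature, see \cite{And06,HS96}. The manifolds in Theorem \ref{thm_main} behave differently:

\begin{corintro}\label{cor_top}
For $\min_j|\sigma_j|$ sufficiently large, the Einstein manifolds $M_\sigma$ are aspherical, their fundamental groups have Kazhdan's property (T), and they are not homotopy equivalent to any closed manifold of non-positive sectional curvature. Each homotopy type occurs for only finitely many of these $\sigma$.
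\end{corintro}

Thus we obtain infinitely many such manifolds in each dimension $4n\geq 8$, none of them homotopy equivalent to a locally symmetric space.

We next describe the metric which is glued in. In the real hyperbolic case it is the explicit toral black hole metric. Here we know of no explicit formula, so both its existence and its non-degeneracy have to be proved. For $0\neq\sigma_0\in\Z$ let
\[
 B:=\big(\N/\ZZ\sigma_0\big)\times_{S^1}\CC\ \longrightarrow\ \N/\RR\sigma_0,\qquad S^1=\RR\sigma_0/\ZZ\sigma_0 .
\]
The group $\N$ acts on this line bundle with cohomogeneity one, and the zero section is a singular orbit. We denote by $\DE=\nabla^*\nabla-2\mathring R$ the Einstein operator on symmetric $2$-tensors.

\begin{teointro}\label{thm_model}
Let $(X,g_X)$ be $\HHn$, $n\geq2$, or $\OH$. For a suitable $\sigma_0$ there is a complete $\N$-invariant Einstein metric $g_B$ on $B$ with the following properties:
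\begin{enumerate}[(i)]
\item In horospherical coordinates, $g_B-g_X$ and all its derivatives decay exponentially in the distance $r$ from the singular orbit.
\item Every bounded $\N$-invariant solution of $\DE k=0$ on $(B,g_B)$ vanishes.
\end{enumerate}
\end{teointro}

The method behind Theorem \ref{thm_model} comes from B\"ohm and Lafuente's proof of the Alekseevskii conjecture \cite{BL23}. They study Einstein metrics invariant under a nilpotent group. Using Lauret's moment map description of the Ricci curvature of the orbits \cite{Lau06,Lau10}, they derive differential inequalities on the orbit space for a weighted volume of the orbits and for their scalar curvature. When there is a cocompact group of symmetries, the divergence theorem turns these inequalities into rigidity; see \cite{BL25,MW26} for the splitting theorems to which this has led. Without cocompactness there are inhomogeneous examples, such as those in \cite{Tho24}. We apply their mechanism to the \emph{linearised} Einstein equation on a half-line with a singular orbit. The rigidity it gives there is exactly the non-degeneracy that a gluing construction needs.

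\subsection{Proof outline of Theorem \ref{thm_model}}

Away from the singular orbit an invariant metric has the form $dr^2+h(r)$, with $h(r)$ left-invariant on $\N$. For existence we use a diagonal ansatz. The two scale-invariant structure constants of the orbits then satisfy a system to which the maximum principle applies, and a solution follows from Schauder's fixed point theorem.

In (ii) the tensor $k$ is not assumed to be diagonal. We first show that it decays faster than the volume of the orbits grows. After a change of gauge it becomes a curve $E(r)$ of symmetric endomorphisms of $\ngo$. Two identities then finish the proof.

The first uses the Lorentzian form $\lla E,F\rra=\tr E\tr F-\tr EF$, familiar from the Hamiltonian approach to the Einstein equation \cite{DeW67,DW00}. The shape operator $L$ of the orbits is time-like for this form. If $Z$ denotes the part of $E$ orthogonal to $L$, then
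\[
 \Delta\big(-\lla Z,Z\rra\big)\geq0
\]
by Proposition \ref{prop_sub}. The sign comes from the monotonicity of the Ricci curvature of nilmanifolds \cite[$\S$9]{BL23}.

A priori this subharmonic function has a pole at the singular orbit. The second identity rules that out. Along our solution the weighted volume of \cite{BL23} satisfies its differential inequality with equality, and linearising this equation gives a conservation law (Proposition \ref{prop_cons}). It forces the volume of the singular orbit to be stationary, which removes the pole. The maximum principle then gives $Z=0$.

\subsection{Proof outline of Theorem \ref{thm_main}}

We follow the general scheme of \cite{And06,Bam12}. Gluing quotients of $B$ into $M$ gives an almost Einstein metric, and the task is to invert its Einstein operator uniformly. If this were impossible, we would find a non-zero bounded solution of $\DE k=0$ on $M$, on $X$ or on $B$. In the last two cases the cusp lattices become dense in $\N$, so that $k$ is $\N$-invariant. These three cases are excluded by Koiso's argument, by Proposition \ref{prop_cusp} and by Theorem \ref{thm_model}, respectively. Unlike real hyperbolic cusps, ours have no bounded invariant deformations, so unweighted H\"older norms suffice.

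\subsection{Organisation of the article}

$\S$\ref{sec_cusps} recalls the structure of $\HHn$ and $\OH$. The two identities are proved in $\S$\ref{sec_lin}, for an arbitrary nilpotent group, and $\S$\ref{sec_X} treats invariant tensors on $X$. The two parts of Theorem \ref{thm_model} occupy $\S$\ref{sec_exist} and $\S$\ref{sec_nondeg}. Theorem \ref{thm_main} is proved in $\S$\ref{sec_glue} and Corollary \ref{cor_top} in $\S$\ref{sec_top}. The appendices contain two maximum principles (\ref{app_mp}) and standard facts on the Einstein operator (\ref{app_E}).

\subsection{Notation}

Einstein metrics satisfy $\ric(g)=-\lambda g$ with $\lambda>0$. We identify $\Z$ with its Lie algebra $\zg$, and $\ngo$ with the left-invariant vector fields on $\N$. For a metric $dr^2+h(r)$ on $I\times\N$ we denote by:
\begin{itemize}
\item $L=\frac12h^{-1}h'$ the shape operator of the orbits, and $H=\tr L$;
\item $V$ the volume density of the orbits, so that $H=V'/V$;
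\item $\Delta f=f''+Hf'$ the Laplacian of a function of $r$;
\item $\Ric$ and $\scal$ the Ricci endomorphism and scalar curvature of $h(r)$;
\item $\la E,F\ra=\tr EF^t$, the transpose being taken with respect to $h(r)$;
\item $\dot E=E'+[L,E]$ the covariant derivative along $\partial_r$ of a curve of endomorphisms of $\ngo$. A dot has the same meaning for other invariant tensors.
\end{itemize}

\section{The cusps of \texorpdfstring{$\HHn$ and $\OH$}{HHn and OH2}}\label{sec_cusps}

We refer to \cite{BTV95} for the following facts. Let $X$ be $\HHn$, $n\geq2$, or $\OH$. The Lie algebra of $\N$ carries an inner product $h_0$ and splits orthogonally as $\ngo=\vg\oplus\zg$, with $[\vg,\vg]=\zg$ the centre. The dimensions $p=\dim\vg$ and $m=\dim \zg$ are
\[
 (p,m)=(4n-4,3)\qquad\text{or}\qquad(p,m)=(8,7).
\]
Define $J_z\in\mathfrak{so}(\vg)$ by $h_0(J_zv,w)=h_0(z,[v,w])$. Then
\begin{equation}\label{eqn_J}
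 J_z^2=-|z|^2\Id,\qquad J_{z_1}\cdots J_{z_m}=\pm\Id
\end{equation}
for all $z\in\zg$ and every orthonormal basis $\{z_i\}$ of $\zg$. The isometric automorphisms of $\ngo$ act transitively on the unit sphere of $\zg$.

Let $D$ be the derivation which is $\frac12$ on $\vg$ and $1$ on $\zg$, and put
\[
 Q:=\tr D=\tfrac p2+m,\qquad\lambda:=\tr D^2=\tfrac p4+m .
\]
The symmetric metric with sectional curvature in $[-1,-\frac14]$ is
\[
 g_X=dr^2+e^{r}h_0|_\vg+e^{2r}h_0|_\zg\qquad\text{on }X=\RR\times\N .
\]
It satisfies $\ric(g_X)=-\lambda g_X$, and its orbits have $L=D$ and $\Ric=QD-\lambda\Id$. For $t\in\RR$, the map $(r,n)\mapsto(r+t,e^{-tD}n)$ is an isometry, where $e^{-tD}$ also denotes the corresponding automorphism of $\N$.

The next lemma fails for real and complex hyperbolic space.

\begin{lemma}\label{lem_der}
A symmetric derivation $E$ of $\ngo$ which commutes with $D$ is a multiple of $D$.
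\end{lemma}

\begin{proof}
The map $E$ preserves $\vg$ and $\zg$. Let $\{z_i\}$ be an orthonormal eigenbasis of $E|_\zg$, with eigenvalues $\epsilon_i$. The derivation property reads $J_{z_i}E+EJ_{z_i}=\epsilon_iJ_{z_i}$ on $\vg$. Multiplying by $J_{z_i}^{-1}$ and taking traces, we see that all the $\epsilon_i$ have the same value $\epsilon$. Hence $(E-\epsilon D)|_\vg$ anticommutes with each $J_{z_i}$. As $m$ is odd, it anticommutes with their product $\pm\Id$, and so it vanishes.
\end{proof}

\section{The linearised Einstein equation with nilpotent symmetry}\label{sec_lin}

In this section $\N$ is any nilpotent Lie group of dimension $d\geq2$, with Lie bracket $\mu$. A metric $g=dr^2+h(r)$ on $I\times\N$ satisfies $\ric(g)=-\lambda g$ if and only if
\begin{align}
 L'+HL&=\Ric+\lambda\Id,\label{eqn_tan}\\
 H^2-|L|^2&=\scal+(d-1)\lambda,\label{eqn_ham}
\end{align}
and $\tr(L\ad U)=0$ for all $U\in\ngo$; see \cite{EW00}. We write $G$ for the right-hand side of \eqref{eqn_ham}.

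Let $\tau(F)\mu=F\mu(\cdot,\cdot)-\mu(F\cdot,\cdot)-\mu(\cdot,F\cdot)$, which vanishes precisely when $F$ is a derivation. Lauret's formula \cite[Prop.~3.5]{Lau06} states that, for symmetric $F$,
\begin{equation}\label{eqn_mm}
 \la\Ric,F\ra=\tfrac14\la\tau(F)\mu,\mu\ra .
\end{equation}
Here $|\mu|^2=\sum_{i,j}|\mu(e_i,e_j)|^2$ for an $h$-orthonormal basis $\{e_i\}$. Define a symmetric, non-negative operator $\pca$ on symmetric endomorphisms by
\begin{equation}\label{eqn_P}
 \la\pca E,F\ra=\la[L,E],[L,F]\ra+\tfrac12\la\tau(E)\mu,\tau(F)\mu\ra .
\end{equation}
Since $\tau(\Id)\mu=-\mu$, we have $\tr\pca E=-2\la\Ric,E\ra$.

A \emph{Jacobi field} along an Einstein metric $dr^2+h(r)$ is a curve $E(r)$ of $h(r)$-symmetric endomorphisms such that the variation $2h(E\,\cdot,\cdot)$ of $h$ solves the linearisations of \eqref{eqn_tan} and \eqref{eqn_ham}. For example, $L$ is a Jacobi field, because the equations are invariant under translation in $r$. We put
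\[
 \lla E,F\rra:=\tr E\,\tr F-\la E,F\ra .
\]
This form is positive on $\Id$ and negative definite on trace-free endomorphisms.

\begin{lemma}\label{lem_lin}
A Jacobi field $E$ with trace $e$ satisfies
\begin{align}
 \ddot E+H\dot E+\dot e\,L&=\pca E,\label{eqn_J1}\\
 \lla\dot E,L\rra&=-\la\Ric,E\ra .\label{eqn_J2}
\end{align}
\end{lemma}

\begin{proof}
Denote the variation by $\partial_t$. From $L=\frac12h^{-1}h'$ we get $\partial_tL=E'+2[L,E]=\dot E+[L,E]$. Hence $\partial_tH=\dot e$ and
\[
 \partial_t(L'+HL)=\ddot E+H\dot E+\dot e\,L+[L'+HL,E]-[L,[L,E]].
\]
The map $e^{tE}$ is an isometric isomorphism from $(\ngo,\mu,h(e^{tE}\cdot,e^{tE}\cdot))$ to $(\ngo,e^{tE}\cdot\mu,h)$. Differentiating \eqref{eqn_mm}, as in \cite[$\S$9]{BL23}, we find that $\partial_t\Ric-[\Ric,E]$ is symmetric and that
\[
 \la\partial_t\Ric-[\Ric,E],F\ra=\tfrac12\la\tau(E)\mu,\tau(F)\mu\ra
\]
for all symmetric $F$. By \eqref{eqn_tan} the two commutators with $E$ cancel, which gives \eqref{eqn_J1}. Taking $F=\Id$ gives $\partial_t\scal=-2\la\Ric,E\ra$. Since $\partial_t(H^2-|L|^2)=2\lla\dot E,L\rra$, we obtain \eqref{eqn_J2}.
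\end{proof}

We will use \eqref{eqn_tan} and \eqref{eqn_J1} in the following form. For every symmetric $F$,
\begin{align}
 \lla\dot L+HL,F\rra&=G\tr F-\la\Ric,F\ra,\label{eqn_Lpair}\\
 \lla\ddot E+H\dot E+\dot e\,L,F\rra&=-2\la\Ric,E\ra\tr F-\la\pca E,F\ra .\label{eqn_Epair}
\end{align}

Suppose that $G=\lla L,L\rra$ is positive. Then $-\lla\cdot,\cdot\rra$ is positive definite on the $\lla\cdot,\cdot\rra$-orthogonal complement of $L$. We denote the projection to this complement by $\perp$. The following is our key estimate.

\begin{proposition}\label{prop_sub}
Assume that $G>0$, and let $E$ be a Jacobi field. Write $E=sL+Z$ with $Z=E^\perp$, and put
\[
 f:=-\lla Z,Z\rra=G^{-1}\lla E,L\rra^2-\lla E,E\rra\geq0 .
\]
Then $\Delta f\geq0$. If $f\equiv0$, then $E$ is a constant multiple of $L$.
\end{proposition}

\begin{proof}
Set $z:=\tr Z$ and $t:=G^{-1}\la\Ric,Z\ra$. By \eqref{eqn_Lpair} and $\lla L,Z\rra=0$,
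\begin{equation}\label{eqn_LZ}
 \lla\dot L,Z\rra=-\lla L,\dot Z\rra=G(z-t).
\end{equation}
Equation \eqref{eqn_J2} holds for both $E$ and $L$. Subtracting $s$ times the second from the first gives $\dot s\,G+\lla\dot Z,L\rra=-Gt$, that is,
\begin{equation}\label{eqn_s}
 \dot s=z-2t .
\end{equation}
In the same way, \eqref{eqn_J1} shows that $\ddot Z+H\dot Z+2\dot s\,\dot L-\pca Z$ is a multiple of $L$. Pairing with $Z$, and using $\tr\pca Z=-2Gt$, we get
\[
 -\lla\ddot Z+H\dot Z,Z\rra=2G(z-2t)(z-t)+2Gtz+\la\pca Z,Z\ra .
\]
By \eqref{eqn_LZ} we also have $\lla\dot Z,\dot Z\rra=\lla\dot Z^\perp,\dot Z^\perp\rra+G(z-t)^2$. Therefore
\[
 \tfrac12\Delta f=-\lla\dot Z^\perp,\dot Z^\perp\rra+\la\pca Z,Z\ra+G\big((z-t)^2+2t^2\big),
\]
and each of the three terms is non-negative. If $f\equiv0$, then $Z\equiv0$, and $s$ is constant by \eqref{eqn_s}.
\end{proof}

Suppose now that $D$ is a derivation of $\ngo$ which is symmetric for every $h(r)$, and put $Q=\tr D$. Then $[L,D]=0$, so $\dot D=0$ and $\pca D=0$. Moreover $\la\Ric,D\ra=0$ by \eqref{eqn_mm}. Thus \eqref{eqn_tan} gives
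\begin{equation}\label{eqn_weighted}
 \big(V\la L,D\ra\big)'=\lambda Q\,V .
\end{equation}
For the groups of $\S$\ref{sec_cusps}, the endomorphism $\beta^+$ of \cite{BL23} equals $(Q/\lambda)D$, and $\la L,\beta^+\ra$ is the logarithmic derivative of the weighted volume of the orbits. So \eqref{eqn_weighted} is the equality case of the estimate in \cite[$\S$6]{BL23}. Its linearisation can be integrated once:

\begin{proposition}\label{prop_cons}
For $D$ as above and every Jacobi field $E$ with trace $e$, the function
\[
 \Omega(E):=V\big(\lla\dot E,D\rra+e\,\lla L,D\rra-Q\,\lla E,L\rra\big)
\]
is constant. Moreover, $\Omega(L)=0$.
\end{proposition}

\begin{proof}
By \eqref{eqn_Epair}, \eqref{eqn_Lpair} and \eqref{eqn_J2},
\begin{align*}
 \big(V\lla\dot E,D\rra\big)'&=V\big(-\dot e\,\lla L,D\rra-2Q\la\Ric,E\ra\big),\\
 \big(Ve\,\lla L,D\rra\big)'&=V\big(\dot e\,\lla L,D\rra+QGe\big),\\
 \big(V\lla E,L\rra\big)'&=V\big(Ge-2\la\Ric,E\ra\big).
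\end{align*}
Hence $\Omega(E)'=0$. Finally, $\Omega(L)=V(\lla\dot L+HL,D\rra-QG)=0$ by \eqref{eqn_Lpair}.
\end{proof}

We end the section by relating Jacobi fields to general invariant deformations. An $\N$-invariant symmetric $2$-tensor $k$ on $I\times\N$ is determined by a function $\nu(r)$, a curve $W(r)\in\ngo$ and a curve $F(r)$ of symmetric endomorphisms, via
\begin{equation}\label{eqn_k}
 k(\partial_r,\partial_r)=2\nu,\qquad k(\partial_r,\cdot)|_\ngo=h(W,\cdot),\qquad k|_{\ngo\times\ngo}=2h(F\,\cdot,\cdot).
\end{equation}

\begin{lemma}\label{lem_gauge}
Let $k$ be an $\N$-invariant solution of the linearised Einstein equation. Choose $\varphi:I\to\RR$ and $U:I\to\ngo$ with $\varphi'=\nu$ and $U'=W$, and put $Y:=\varphi\,\partial_r+U$. Then $k-\lca_Yg=2h(E\,\cdot,\cdot)$, where
\[
 E=F-\varphi L+\tfrac12\big(\ad U+(\ad U)^t\big)
\]
is a Jacobi field.
\end{lemma}

\begin{proof}
The data \eqref{eqn_k} of $\lca_Yg$ are $\varphi'$, $U'$ and $\varphi L-\frac12(\ad U+(\ad U)^t)$. Lie derivatives of $g$ solve the linearised Einstein equation.
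\end{proof}

\section{The cusp has no bounded invariant deformations}\label{sec_X}

From now on $\N$ is as in $\S$\ref{sec_cusps}. We express $\N$-invariant tensors $T$ on $(I\times\N,dr^2+h(r))$ in an invariant orthonormal frame $\{\partial_r,e_i\}$ which is parallel along $\partial_r$. Then $\nabla_{e_i}T=\Theta_iT$ for skew-symmetric matrices $\Theta_i(r)$. Since $\N$ is unimodular, $\sum_i\nabla_{e_i}e_i=-H\partial_r$, and so
\begin{equation}\label{eqn_rough}
 \nabla^*\nabla T=-\ddot T-H\dot T+\textstyle\sum_i\Theta_i^t\Theta_iT .
\end{equation}
In particular, on invariant symmetric $2$-tensors,
\begin{equation}\label{eqn_A}
 \DE k=-\ddot k-H\dot k+\aca k,\qquad\aca:=\textstyle\sum_i\Theta_i^t\Theta_i-2\mathring R,
\end{equation}
with $\aca(r)$ symmetric. On $X$ the frame is invariant under the isometries $(r,n)\mapsto(r+t,e^{-tD}n)$, so the matrices $\Theta_i$ and $\aca$ are constant, and $H=Q$.

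The positivity of $\aca$ on $X$ is known from the work of Biquard and Bamler \cite{Biq00,Bam15}. We include a short proof based on $\S$\ref{sec_lin}.

\begin{proposition}\label{prop_cusp}
On $X$ the matrix $\aca$ is positive definite. Every bounded $\N$-invariant solution of $\DE k=0$ on $X$ vanishes.
\end{proposition}

\begin{proof}
Suppose that $\aca k_0=\kappa k_0$ with $k_0\neq0$ and $\kappa\leq0$. Choose $s\in\CC$ with $s^2+Qs=\kappa$ and $\operatorname{Re}s<0$. We complexify all tensors and extend all pairings bilinearly. Then $k=e^{sr}k_0$ solves $\DE k=0$.

By \eqref{eqn_rough}, an invariant tensor $T=e^{sr}T_0$ with $\nabla^*\nabla T+cT=0$ for some $c>0$ must vanish, because $\sum_i\Theta_i^t\Theta_i+c-\kappa$ is positive definite. Applying this to $\tr k$ and $\divg k$, by means of \eqref{eqn_comm}, we see that both vanish. So $k$ solves the linearised Einstein equation.

In the notation of \eqref{eqn_k} we have $\nu=e^{sr}\nu_0$ and $W=e^{r(s-D)}W_0$. Apply Lemma \ref{lem_gauge} with $\varphi=s^{-1}\nu$ and $U=(s-D)^{-1}W$. In the parallel frame, $Y=e^{sr}Y_0$ and $E=e^{sr}E_0$. Put $e_0=\tr E_0$ and $\delta=\la D,E_0\ra$. Equation \eqref{eqn_J1} becomes
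\[
 \kappa E_0+se_0D=\pca E_0 .
\]
Pair this with $D$ and divide by $s$. Also insert $\Ric=QD-\lambda\Id$ in \eqref{eqn_J2}. The results are
\[
 (s+Q)\,\delta+\lambda e_0=0,\qquad(Q-s)\,\delta+(Qs-\lambda)\,e_0=0 .
\]
This system has determinant $Q(\kappa-2\lambda)\neq0$, so $e_0=\delta=0$ and $\pca E_0=\kappa E_0$. Now $\pca\geq0$, and its kernel is spanned by $D$, by \eqref{eqn_P} and Lemma \ref{lem_der}. Since $\delta=0$, it follows that $E_0=0$. Thus $k=\lca_Yg_X$. By \eqref{eqn_Y} we have $\nabla^*\nabla Y+\lambda Y=0$, so $Y=0$ and $k=0$, a contradiction.

Let $\kappa_0>0$ be the least eigenvalue of $\aca$. By \eqref{eqn_A}, an invariant solution of $\DE k=0$ satisfies $\Delta|k|\geq\kappa_0|k|$ wherever $k\neq0$. The second claim now follows from Lemma \ref{lem_mp2}.
\end{proof}

\section{Proof of Theorem \ref{thm_model}: existence}\label{sec_exist}

Fix a unit vector $z_0\in\zg$ and let $\zg'$ be its orthogonal complement in $\zg$. Put $q:=m-1$ and $d:=p+m$. We look for a metric
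\begin{equation}\label{eqn_ansatz}
 g_B=dr^2+a(r)^2h_0|_\vg+b(r)^2h_0|_{\zg'}+c(r)^2h_0|_{\RR z_0},\qquad r>0 .
\end{equation}
Set
\[
 x:=b/a^2,\qquad y:=c/a^2,\qquad w:=qx^2+y^2,\qquad V=a^pb^qc .
\]
By \eqref{eqn_J}, the eigenvalues of $\Ric$ on $\vg$, $\zg'$ and $\RR z_0$ are $-\frac12w$, $\frac p4x^2$ and $\frac p4y^2$. In particular $\scal=-\frac p4w$. Equation \eqref{eqn_tan} reads
\[
 \Delta\log a=\lambda-\tfrac12w,\qquad\Delta\log b=\lambda+\tfrac p4x^2,\qquad\Delta\log c=\lambda+\tfrac p4y^2 .
\]
Since $V=a^{p+2m}x^qy$, this is equivalent to the following system for $V$, $\xi:=\log x$ and $\eta:=\log y$:
\begin{equation}\label{eqn_sys}
\begin{aligned}
 V''&=KV,&\qquad K&:=d\lambda-\tfrac p4w,\\
 \Delta\xi&=F_1,& F_1&:=(\tfrac p4+q)x^2+y^2-\lambda,\\
 \Delta\eta&=F_2,& F_2&:=qx^2+(\tfrac p4+1)y^2-\lambda .
\end{aligned}
\end{equation}
Let $\bar x:=(\lambda/(\lambda-1))^{1/2}$. Using $\lambda=\frac p4+q+1$ and $p\geq4$, one checks that on the rectangle $1\leq x\leq\bar x$, $0\leq y\leq1$,
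\begin{equation}\label{eqn_signs}
 F_1|_{x=1}\leq0,\qquad F_1|_{x=\bar x}\geq0,\qquad F_2|_{y=1}\geq0,\qquad F_2|_{y\leq1/2}\leq0 .
\end{equation}
On this rectangle we also have $w\leq\lambda$, and hence
\begin{equation}\label{eqn_G}
 1\leq K\leq d\lambda,\qquad G=(d-1)\lambda-\tfrac p4w\geq\lambda .
\end{equation}

\begin{lemma}\label{lem_exist}
The system \eqref{eqn_sys} has a solution on $(0,\infty)$ such that $V/r$, $\xi$ and $\eta-\log r$ extend to smooth even functions on $\RR$, $V'(0)=1$, and
\begin{equation}\label{eqn_box}
 1\leq x\leq\bar x,\qquad\tfrac12\tanh(r/2)\leq y\leq1 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $T>1$. Let $\mathcal C\subset C([0,T])^2$ be the closed convex set of pairs $(x,y)$ with $1\leq x\leq\bar x$ and $0\leq y\leq1$. Given such a pair, solve $V''=KV$ with $V(0)=0$ and $V'(0)=1$. By \eqref{eqn_G} and Sturm comparison,
\[
 \coth r\leq H\leq\sqrt{d\lambda}\,\coth(\sqrt{d\lambda}\,r).
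\]
Define $\xi$ and $\eta$ by $\xi(T)=\eta(T)=0$ and
\begin{equation}\label{eqn_int}
 V\xi'=\int_0^rVF_1,\qquad V\eta'=1+\int_0^rVF_2,
\end{equation}
where $F_1$ and $F_2$ are evaluated at the given pair. The functions $V^{-1}\int_0^rV$ and $V^{-1}-r^{-1}$ are bounded independently of $(x,y)$ and $T$. Hence $\xi$ and $\eta-\log r$ are Lipschitz with a uniform constant. It follows that
\[
 (x,y)\longmapsto\big(\min\{\max\{e^\xi,1\},\bar x\},\ \min\{e^\eta,1\}\big)
\]
is a continuous map from $\mathcal C$ to itself with precompact image. By Schauder's theorem it has a fixed point.

At the fixed point we apply Lemma \ref{lem_mp1} four times, using \eqref{eqn_signs}. On $\{\xi<0\}$ we have $x=1$, so $\Delta\xi\leq0$. On $\{\xi>\log\bar x\}$ we have $x=\bar x$, so $\Delta\xi\geq0$. On $\{\eta>0\}$ we have $y=1$, so $\Delta\eta\geq0$. Hence these three sets are empty, and $x=e^\xi$, $y=e^\eta$. Lastly, $\psi:=\log(\frac12\tanh(r/2))$ satisfies
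\[
 \Delta\psi=\frac{H-\coth r}{\sinh r}\geq0,\qquad\lim_{r\to0}V(\psi-\eta)'=0 .
\]
On $\{\eta<\psi\}$ we have $y\leq\frac12$, so $\Delta\eta\leq0$. Hence $\eta\geq\psi$.

Now let $T\to\infty$. By \eqref{eqn_box} and the Lipschitz bounds, a subsequence converges locally uniformly to a solution of $V''=KV$ and \eqref{eqn_int} on $(0,\infty)$ which satisfies \eqref{eqn_box}.

It remains to prove smoothness. Extend $\hat V:=V/r$, $\xi$ and $\hat\eta:=\eta-\log r$ evenly. The quantities $K$, $F_1$, $F_2$ are smooth functions of $r^2$, $\xi$, $\hat\eta$, and
\begin{gather*}
 \hat V=1+r^2\!\int_0^1t(1-t)(K\hat V)(tr)\,dt,\qquad
 \xi'=\frac r{\hat V}\int_0^1t\,(F_1\hat V)(tr)\,dt,\\
 \hat\eta'=\frac{1-\hat V}{r\hat V}+\frac r{\hat V}\int_0^1t\,(F_2\hat V)(tr)\,dt .
\end{gather*}
If $\hat V,\xi,\hat\eta\in C^j$, these formulae give $\xi,\hat\eta\in C^{j+1}$. Also $V''=KV$ gives $V\in C^{j+2}$, and so $\hat V\in C^{j+1}$. The claim follows by induction.
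\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_model}, (i)]
Take the solution from Lemma \ref{lem_exist} and define $a,b,c$ by $a^{p+2m}=V/(x^qy)$, $b=xa^2$ and $c=ya^2$. Then $a$, $b$ and $c/r$ are smooth, even and positive, and \eqref{eqn_tan} holds.

We check the remaining Einstein equations. We have $\tr(L\ad U)=0$, because $L$ is diagonal and $\ad U$ maps $\vg$ to $\zg$ and $\zg$ to $0$. By \eqref{eqn_tan} and $\scal'=-2\la\Ric,L\ra$, both $V^2(H^2-|L|^2)$ and $V^2G$ have derivative $2V^2(HG-\la\Ric,L\ra)$. Both tend to $0$ as $r\to0$. Hence \eqref{eqn_ham} holds.

Next we determine the asymptotics. By \eqref{eqn_box}, the function $f:=\xi-\eta$ is bounded on $[1,\infty)$ and satisfies $0\leq\xi\leq f$ and $0\leq-\eta\leq f$. Moreover,
\[
 \Delta f=\tfrac p4(x^2-y^2)\geq\tfrac p2y^2f ,
\]
and $y$ is bounded away from zero on $[1,\infty)$. By Lemma \ref{lem_mp2}, $x-1$ and $y-1$ are $O(e^{-\varepsilon r})$ for some $\varepsilon\in(0,1)$. Since $d\lambda-\frac p4m=Q^2$, we obtain
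\[
 H'+H^2=Q^2+O(e^{-\varepsilon r}),\qquad L'+HL=QD+O(e^{-\varepsilon r}).
\]
As $H\geq1$, it follows first that $H-Q$, and then that $L-D$, is $O(e^{-\varepsilon r})$. Differentiating the equations gives the same decay for all derivatives. In particular $ae^{-r/2}$ has a positive limit.

Replacing $(a,b,c)$ by $(ta,t^2b,t^2c)$, $t>0$, leaves $x$, $y$ and $L$ unchanged and multiplies $V$ by a constant. So we may assume that this limit is $1$. Then $ae^{-r/2}$, $be^{-r}$ and $ce^{-r}$ converge to $1$ exponentially, with all derivatives.

Finally, put $\ell:=2\pi/c'(0)$ and $\sigma_0:=\ell z_0$. The one-form $h_0(z_0,\cdot)$ is a multiple of a connection form on the circle bundle $\N/\ZZ\sigma_0\to\N/\RR\sigma_0$, while $h_0|_\vg$ and $h_0|_{\zg'}$ descend to the base. Since $a$ and $b$ are even, $c$ is odd and $\ell c'(0)=2\pi$, the metric \eqref{eqn_ansatz} extends smoothly over the zero section of $B$. It is complete, because $\N$ acts transitively on the level sets of $r$ and $r$ is the distance from the zero section.
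\end{proof}

\section{Proof of Theorem \ref{thm_model}: non-degeneracy}\label{sec_nondeg}

Let $k$ be a bounded $\N$-invariant solution of $\DE k=0$ on $B$. We work in the frame obtained by normalising an $h_0$-orthonormal basis adapted to $\vg\oplus\zg'\oplus\RR z_0$. It is parallel along the radial geodesics and extends smoothly along them to $r=0$. The components of $k$ are therefore smooth on $[0,\infty)$. We write $F_{00}$ for the diagonal entry of an endomorphism $F$ in the direction of $z_0$.

\subsection{Step 1: $k$ decays quickly and is an Einstein deformation}

As $r\to\infty$, we have $H\to Q$, and $\aca(r)$ converges to the corresponding matrix of $X$. By Proposition \ref{prop_cusp} there is $\kappa>0$ such that $\Delta|k|\geq\kappa|k|$ for large $r$, wherever $k\neq0$. If $s>Q$ is close enough to $Q$, then $s^2-Hs\leq\kappa$ for large $r$. Lemma \ref{lem_mp2} gives $|k|=O(e^{-sr})$. The equation \eqref{eqn_A} then yields
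\begin{equation}\label{eqn_decay}
 |k|+|\dot k|=O(e^{-sr}),\qquad\text{whereas}\qquad V=O(e^{Qr}).
\end{equation}
The norms of $\tr k$ and $\divg k$ are $\N$-invariant and tend to zero at infinity, so they attain their maxima on $B$. By \eqref{eqn_comm} and the maximum principle, both vanish. Thus $k$ solves the linearised Einstein equation.

\subsection{Step 2: The associated Jacobi field}

Apply Lemma \ref{lem_gauge} with
\[
 \varphi(r):=\int_0^r\nu,\qquad U(r):=-\int_r^\infty W .
\]
Let $\varphi_\infty:=\lim_{r\to\infty}\varphi$. The functions $a,b,c$ are increasing for large $r$, and the structure constants of $\ngo$ in our frame are bounded, together with their derivatives. Hence \eqref{eqn_decay} gives
\begin{equation}\label{eqn_Einf}
 E+\varphi_\infty L=O(e^{-sr}),\qquad\dot E+\varphi_\infty\dot L=O(e^{-sr})\qquad(r\to\infty).
\end{equation}
The vector field $Y=\varphi\,\partial_r+U$ has bounded norm on $(0,\infty)$. Near $r=0$ this uses that $c(r)\int_r^1c^{-1}$ is bounded.

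Let $\pi_0$ be the projection onto $\RR z_0$. Near $r=0$ we have
\begin{equation}\label{eqn_L0}
 L=r^{-1}\pi_0+O(r),\qquad\lla F,L\rra=r^{-1}(\tr F-F_{00})+O(r)\,|F| .
\end{equation}
Since $\varphi(0)=0$, the term $\varphi L$ in $E$ is smooth on $[0,\infty)$. So is $\ad U$, which depends only on the $\vg$-component of $U$. Hence $E$ is smooth on $[0,\infty)$.

The circle $\RR\sigma_0/\ZZ\sigma_0$ fixes the singular orbit and rotates its normal planes. So $k$ is a multiple of $g_B$ on these planes, which in the notation of \eqref{eqn_k} means $F_{00}(0)=\nu(0)$. Also $(\varphi L)_{00}\to\nu(0)$ as $r\to0$, and $(\ad U)_{00}=0$. Therefore
\begin{equation}\label{eqn_E00}
 E_{00}(0)=0 .
\end{equation}

\subsection{Step 3: The volume of the singular orbit is stationary}

The derivation $D$ is symmetric for each $h(r)$, so Proposition \ref{prop_cons} applies. Thus $\Omega(E)=\Omega(E+\varphi_\infty L)$ is constant. By \eqref{eqn_decay} and \eqref{eqn_Einf} it tends to zero as $r\to\infty$, so it vanishes identically. Letting $r\to0$, and using \eqref{eqn_L0} and \eqref{eqn_E00}, we obtain
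\[
 0=V'(0)\big((Q-1)\tr E(0)-Q\tr E(0)\big)=-V'(0)\tr E(0).
\]
Hence $\tr E-E_{00}$ vanishes at $r=0$. By \eqref{eqn_L0}, $\lla E,L\rra$ is bounded near $r=0$.

\subsection{Step 4: $k$ vanishes}

By \eqref{eqn_G} we may apply Proposition \ref{prop_sub}. The function
\[
 f=G^{-1}\lla E,L\rra^2-\lla E,E\rra\geq0
\]
is bounded near $r=0$ by Step 3, and it tends to zero at infinity by \eqref{eqn_Einf}. Moreover $Vf'$ is non-decreasing. If $Vf'$ were negative at some $r_1$, then $f'\leq-\mathrm{const}/r$ on $(0,r_1]$, and $f$ would be unbounded. So $f$ is non-decreasing, and therefore $f\equiv0$. It follows that $E$ is a constant multiple of $L$. Since $E$ is bounded near $r=0$ and $L$ is not, $E=0$.

We have shown that $k=\lca_Yg_B$ for $r>0$. As $\divg k=0$ and $\N$ is unimodular,
\[
 \big(V\,k(Y,\partial_r)\big)'=V\divg\big(k(Y,\cdot)\big)=\tfrac12V|k|^2 .
\]
The function $V\,k(Y,\partial_r)$ tends to zero at both ends of $(0,\infty)$, because $Y$ is bounded, $V(0)=0$ and \eqref{eqn_decay} holds. Integrating, we conclude that $k=0$. This completes the proof of Theorem \ref{thm_model}. \qed

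\section{Proof of Theorem \ref{thm_main}: Dehn filling}\label{sec_glue}

\subsection{Step 1: An almost Einstein metric}

Write the cusps of $M$ as disjoint sets $C_j=(-\infty,1]\times\Gamma_j\backslash\N$, each with the metric $g_X$. We denote the first coordinate by $\rho$, and we measure $|\sigma_j|$ at $\rho=0$, that is, with $h_0$. Put
\[
 R_j:=\log(|\sigma_j|/\ell),\qquad R:=\min_jR_j .
\]
Choose an isometric automorphism $o_j$ of $\N$ such that $\alpha_j:=o_j\circ e^{-R_jD}$ maps $\sigma_j$ to $\sigma_0$.

The group $\alpha_j(\Gamma_j)/\ZZ\sigma_0$ is discrete in $\N/\ZZ\sigma_0$, which acts properly on $B$. It acts freely, because $\sigma_j$ is primitive. Hence
\[
 B_j:=\alpha_j(\Gamma_j)\backslash\{r\leq R_j+1\}
\]
is a compact manifold with boundary, namely the disc bundle determined by $\sigma_j$. The map $(\rho,n)\mapsto(\rho+R_j,\alpha_j(n))$ is an isometry of $g_X$. It identifies $\{\rho>-R_j\}\subset C_j$ with the complement of the zero section in $B_j$. Replacing each $C_j$ by $B_j$ gives $M_\sigma$.

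Fix a cut-off function $\chi(\rho)$ which is $0$ for $\rho\leq0$ and $1$ near $\rho=1$. Let $\bar g_\sigma$ be the metric which equals $\chi g_X+(1-\chi)g_B$ on each $B_j$, and $g_M$ elsewhere. By Theorem \ref{thm_model}, (i), the curvature of $\bar g_\sigma$ and each of its covariant derivatives are bounded independently of $\sigma$.

The injectivity radius of $\bar g_\sigma$ is not bounded below. We therefore define H\"older norms of tensors by pulling them back, via the exponential maps, to balls of a small fixed radius in the tangent spaces, and taking the supremum over all base points. On these balls the metrics are uniformly controlled in every $C^j$, so the Schauder estimates hold with uniform constants. We fix the H\"older exponent $\frac12$. Again by Theorem \ref{thm_model}, (i),
\begin{equation}\label{eqn_error}
 \|\ric(\bar g_\sigma)+\lambda\bar g_\sigma\|_{C^{0,1/2}}\leq Ce^{-\varepsilon R}.
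\end{equation}

\subsection{Step 2: The Einstein operator is uniformly invertible}

\begin{proposition}\label{prop_inv}
There are $C$ and $R_0$ such that, for $R\geq R_0$, the Einstein operator of $\bar g_\sigma$ is an isomorphism $C^{2,1/2}\to C^{0,1/2}$, and
\[
 \|k\|_{C^{2,1/2}}\leq C\,\|\DE k\|_{C^{0,1/2}} .
\]
\end{proposition}

\begin{proof}
The operator is elliptic and self-adjoint on a closed manifold, so it suffices to prove the estimate. Suppose that it fails. Then there are fillings $\sigma^i$ with $R\to\infty$, and tensors $k_i$ with $\|k_i\|_{C^{2,1/2}}=1$ and $\|\DE k_i\|_{C^{0,1/2}}\to0$. By the Schauder estimates there are points $u_i$ at which $|k_i|$ is bounded away from zero. After passing to a subsequence, one of the following occurs.

\emph{Case 1: the $u_i$ stay in a compact subset of $M$.} The metrics converge smoothly to $g_M$ on compact sets. A subsequence of $k_i$ converges in $C^2_{\rm loc}$ to a non-zero bounded solution of $\DE k=0$ on $M$. This contradicts Lemma \ref{lem_koiso}.

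\emph{Case 2: $u_i\in B_j$ for a fixed $j$, and $r(u_i)$ is bounded.} Lift $k_i$ to $\{r\leq R_j\}\subset B$, where the metric is $g_B$. The lift is invariant under $\Lambda_i:=\alpha_j(\Gamma_j)$. Choose a compact set $\mathcal F\subset\N$ with $\N=\Gamma_j\mathcal F$. Then $\N=\Lambda_i\,\alpha_j(\mathcal F)$, and $\alpha_j(\mathcal F)$ shrinks to the identity as $i\to\infty$. This has two consequences: the $u_i$ have lifts in a fixed compact subset of $B$, and every element of $\N$ is a limit of elements of $\Lambda_i$. So a subsequence of $k_i$ converges to a non-zero, bounded, $\N$-invariant solution of $\DE k=0$ on $B$. This contradicts Theorem \ref{thm_model}, (ii).

\emph{Case 3: $u_i\in B_j$ for a fixed $j$, with $r(u_i)\to\infty$ and $\rho_i:=\rho(u_i)\to-\infty$.} Lift $k_i$ to $(-R_j,0)\times\N$, and apply the isometry $(\rho,n)\mapsto(\rho-\rho_i,e^{\rho_iD}n)$ of $g_X$. The resulting domains exhaust $X$, and the metrics converge to $g_X$ by Theorem \ref{thm_model}, (i). The deck groups are $e^{\rho_iD}(\Gamma_j)$, and they become dense in $\N$ as in Case 2. We obtain a non-zero, bounded, $\N$-invariant solution of $\DE k=0$ on $X$. This contradicts Proposition \ref{prop_cusp}.
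\end{proof}

\subsection{Step 3: Perturbation to an Einstein metric}

This step is standard, cf.~\cite{Biq00,And06}. Write $\bar g=\bar g_\sigma$. For a metric $g$ let $\mathrm B_gk:=-\divg_gk+\frac12d\tr_gk$ be the Bianchi operator, and let $\delta_g^*$ be the symmetrised covariant derivative on one-forms. Put
\[
 \Phi(k):=\ric(\bar g+k)+\lambda(\bar g+k)+\delta^*_{\bar g+k}\mathrm B_{\bar g}k .
\]
By \eqref{eqn_dric}, $d\Phi_0$ differs from $\frac12\DE$ by a zeroth order term which is linear in $\ric(\bar g)+\lambda\bar g$. By \eqref{eqn_error} and Proposition \ref{prop_inv}, $d\Phi_0:C^{2,1/2}\to C^{0,1/2}$ has a uniformly bounded inverse for large $R$. The second derivative of $\Phi$ is uniformly bounded on a fixed small ball in $C^{2,1/2}$, and $\|\Phi(0)\|_{C^{0,1/2}}\leq Ce^{-\varepsilon R}$. The contraction principle gives, for large $R$, a tensor $k_\sigma$ with
\begin{equation}\label{eqn_ksigma}
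 \Phi(k_\sigma)=0,\qquad\|k_\sigma\|_{C^{2,1/2}}\leq Ce^{-\varepsilon R}.
\end{equation}
It is smooth by elliptic regularity.

Set $g_\sigma:=\bar g+k_\sigma$ and $\omega:=\mathrm B_{\bar g}k_\sigma$. Applying $\mathrm B_{g_\sigma}$ to the equation $\Phi(k_\sigma)=0$ and using the contracted Bianchi identity, we get
\[
 \nabla^*\nabla\omega-\ric(g_\sigma)(\omega,\cdot)=0 ,
\]
where $\nabla$ is the connection of $g_\sigma$. By \eqref{eqn_error} and \eqref{eqn_ksigma}, $\ric(g_\sigma)<0$ for large $R$. Hence $\omega=0$, and $\ric(g_\sigma)=-\lambda g_\sigma$.

The curvature bound and the convergence on compact subsets of $M$ follow from \eqref{eqn_ksigma} and Theorem \ref{thm_model}, (i). On $B_j$, the volume density of $\bar g_\sigma$ in the coordinate $\rho$ is at most $Ce^{Q\rho}$, and it converges pointwise to that of $g_X$. So the volumes converge by dominated convergence. This proves Theorem \ref{thm_main}. \qed

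\begin{remark}
Keep some of the $\sigma_j$ fixed and let the others tend to infinity. By \eqref{eqn_ksigma}, a subsequence of the $g_\sigma$ converges to a complete finite-volume Einstein metric on the manifold in which only the first set of cusps is filled.
\end{remark}

\section{Proof of Corollary \ref{cor_top}: the topology of the fillings}\label{sec_top}

The group $\Gamma=\pi_1(M)$ is hyperbolic relative to the cusp subgroups $\Gamma_j$ \cite{Far98}. By van Kampen's theorem, $\pi_1(M_\sigma)=\Gamma/\Pi$, where $\Pi$ is the normal closure of the $\sigma_j$. We use the following result from group theory.

\begin{theorem}[\cite{Osi07} for (i); \cite{GMS19,Sun20} for (ii)]\label{thm_group}
Let $\Gamma$ be a finitely generated group which is hyperbolic relative to finitely many subgroups $\Gamma_j$. There is a finite subset of $\Gamma\setminus\{1\}$ such that, for any normal subgroups $\Pi_j\lhd\Gamma_j$ avoiding it, with normal closure $\Pi$ in $\Gamma$:
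\begin{enumerate}[(i)]
\item $\Pi\cap\Gamma_j=\Pi_j$, and $\Gamma/\Pi$ is hyperbolic relative to the groups $\Gamma_j/\Pi_j$;
\item $\Pi$ is the free product of the groups $t\,\Pi_jt^{-1}$, where for each $j$ the element $t$ runs through a suitable set of representatives of $\Gamma/\Gamma_j\Pi$.
\end{enumerate}
\end{theorem}

This applies to $\Pi_j=\ZZ\sigma_j$ once all the $|\sigma_j|$ are large.

\begin{proof}[Proof of Corollary \ref{cor_top}]
Let $\hat M$ be the covering, with fundamental group $\Pi$, of $M$ with its cusps cut off. It is aspherical, and $\Pi$ is free by (ii). So $\hat M$ is homotopy equivalent to a wedge of circles. By (i), its boundary components are copies of $\N/\ZZ\sigma_j\simeq S^1$. By (ii), their fundamental classes form a basis of $H_1(\hat M)$. The universal cover of $M_\sigma$ is obtained by gluing a contractible disc bundle to each of them. By the Mayer--Vietoris sequence it is acyclic, hence contractible. Thus $M_\sigma$ is aspherical.

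Lattices in $\mathrm{Sp}(n,1)$, $n\geq2$, and in $\mathrm F_4^{-20}$ have property (T), and this property passes to quotients; see \cite{BHV08}.

By (i), $\pi_1(M_\sigma)$ contains $\Lambda_j:=\Gamma_j/\ZZ\sigma_j$. This is a lattice in the simply-connected nilpotent group $\N/\RR\sigma_j$, which is non-abelian because $m\geq2$. So $\Lambda_j$ is not virtually abelian. By the solvable subgroup theorem \cite[II.7.8]{BH99}, $\pi_1(M_\sigma)$ is not the fundamental group of a closed non-positively curved manifold.

It remains to distinguish the fillings. In a relatively hyperbolic group, a nilpotent subgroup which is not virtually cyclic is conjugate into a peripheral subgroup, and distinct conjugates of peripheral subgroups have finite intersection. So the conjugates of the $\Lambda_j$ are exactly the maximal subgroups of this kind. Hence $\pi_1(M_\sigma)$ determines the isomorphism types of the $\Lambda_j$.

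The centre of $\Lambda_j$ is $A=(\Gamma_j\cap\Z)/\ZZ\sigma_j$. Identify $\Hom(A,\RR)$ with $\sigma_j^\perp\subset\zg$. The lattice $\Hom(A,\ZZ)$ then has covolume proportional to $|\sigma_j|$. Composing $z\in\Hom(A,\RR)$ with the commutator gives a skew form on $\Lambda_j/A\cong\ZZ^p$. By \eqref{eqn_J}, its determinant is proportional to $|z|^p$. Both constants of proportionality depend only on $\Gamma_j$. The volume of the set on which this determinant is at most $1$, divided by the covolume of $\Hom(A,\ZZ)$, is an isomorphism invariant of $\Lambda_j$. It equals $c_j/|\sigma_j|$, with $c_j>0$ independent of $\sigma$. So the fundamental group bounds all the $|\sigma_j|$, and only finitely many $\sigma$ give the same group.
\end{proof}

\appendix

\section{Two maximum principles}\label{app_mp}

In both lemmas $\Delta f=V^{-1}(Vf')'=f''+Hf'$, for a positive $C^1$ function $V$.

\begin{lemma}\label{lem_mp1}
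Let $f\in C^2((0,T])$ satisfy $f(T)\leq0$ and $\lim_{r\to0}Vf'\geq0$. If $\Delta f\geq0$ on $\{f>0\}$, then $f\leq0$.
\end{lemma}

\begin{proof}
On a component of $\{f>0\}$, the function $Vf'$ is non-decreasing, and its limit at the left endpoint is non-negative. So $f$ is non-decreasing there. This contradicts $f\leq0$ at the right endpoint.
\end{proof}

\begin{lemma}\label{lem_mp2}
Let $I$ be $[r_0,\infty)$ or $\RR$, let $H$ be bounded on $I$, and let $\kappa>0$. Let $f\geq0$ be bounded and continuous on $I$. Assume that $f$ is $C^2$ and satisfies $\Delta f\geq\kappa f$ wherever it is positive.
\begin{enumerate}[(i)]
\item If $I=[r_0,\infty)$, and $s>0$ satisfies $s^2-Hs\leq\kappa$ on $I$, then $f=O(e^{-sr})$.
\item If $I=\RR$, then $f=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\epsilon>0$ with $\epsilon^2+\epsilon\sup|H|\leq\kappa$. For $\delta>0$, let $\psi=f(r_0)e^{-s(r-r_0)}+\delta e^{\epsilon r}$ in case (i), and $\psi=\delta\cosh(\epsilon r)$ in case (ii). Then $\Delta\psi\leq\kappa\psi$, so $f-\psi$ has no positive interior maximum. It is negative at $r_0$ in case (i), and it tends to $-\infty$ at the infinite ends of $I$. Hence $f\leq\psi$. Now let $\delta\to0$.
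\end{proof}

\section{Some formulae involving the Einstein operator}\label{app_E}

The formulae in this appendix can be found in \cite[Chapters 1 and 12]{Bes87}. The first variation of the Ricci tensor is
\begin{equation}\label{eqn_dric}
 d\ric_g(k)=\tfrac12\DE k+\tfrac12\big(\ric\circ\,k+k\circ\ric\big)-\delta^*_g\mathrm B_gk .
\end{equation}
Assume now that $\ric(g)=-\lambda g$. By \eqref{eqn_dric}, a trace-free and divergence-free solution of $\DE k=0$ solves the linearised Einstein equation. The Lichnerowicz Laplacian $\DE-2\lambda$ commutes with the trace and the divergence, so
\begin{equation}\label{eqn_comm}
 \tr\DE k=(\nabla^*\nabla+2\lambda)\tr k,\qquad\divg\DE k=(\nabla^*\nabla+\lambda)\divg k .
\end{equation}
For a vector field $Y$, identified with its dual one-form,
\begin{equation}\label{eqn_Y}
 \mathrm B_g(\lca_Yg)=\nabla^*\nabla Y+\lambda Y .
\end{equation}

The last lemma is Koiso's argument \cite{Koi78}, which needs no change in finite volume.

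\begin{lemma}\label{lem_koiso}
Let $M$ be a complete finite-volume quotient of $X$. Then every bounded solution of $\DE k=0$ on $M$ vanishes.
\end{lemma}

\begin{proof}
By elliptic estimates on $X$, all derivatives of $k$ are bounded. Since $M$ is complete and has finite volume, we may integrate by parts. Viewing $k$ as a $T^*M$-valued one-form, the Weitzenb\"ock formula gives
\[
 0=\int_M\la\DE k,k\ra=\int_M|d^\nabla k|^2+|\divg k|^2+\lambda|k|^2-\la\mathring Rk,k\ra .
\]
Diagonalise $k$ at a point, with eigenvalues $k_i$, and let $K_{ij}<0$ be the sectional curvatures of the coordinate planes. Then
\[
 \lambda|k|^2-\la\mathring Rk,k\ra=-\tfrac12\sum_{i\neq j}K_{ij}(k_i+k_j)^2 .
\]
As $\dim M\geq3$, this is positive unless $k$ vanishes at that point.
\end{proof}

\end{document}
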